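\documentclass[12pt]{article}
\usepackage[margin=3cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{constr}[thm]{Construction}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\DM}{\mathcal{DM}}
\newcommand{\Nor}{\mathrm{Nor}}
\newcommand{\Mp}{\mathcal{M}_{\mathrm{perv}}}
\newcommand{\mcal}{\mathcal{M}}
\newcommand{\ccal}{\mathcal{C}}
\newcommand{\dcal}{\mathcal{D}}
\newcommand{\fcal}{\mathcal{F}}
\newcommand{\kcal}{\mathcal{K}}
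\newcommand{\lcal}{\mathcal{L}}
\newcommand{\pcal}{\mathcal{P}}
\newcommand{\ycal}{\mathcal{Y}}
\newcommand{\nscr}{\mathscr{N}}
\newcommand{\oscr}{\mathscr{O}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator*{\colim}{colim}

\begin{document}
\title{On regulators and the comparison\\ of Voevodsky and Nori motives}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that if the Nori realisation of Voevodsky motives over $\Q$ is faithful, then it is an equivalence over every variety of characteristic zero. We also show that every geometric motive is a direct factor of the pushforward of a shifted Chow motive over a rational function field. It follows that the injectivity of the $\ell$-adic regulator on the higher Chow groups of smooth projective varieties over finitely generated fields implies, with no further assumption, the existence of the motivic t-structure in characteristic zero. In particular it implies the standard conjectures and the Beilinson--Soul\'e vanishing conjecture.
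\end{abstract}
\tableofcontents

\section*{Introduction}

In characteristic zero there are two theories of mixed motives with rational coefficients. In Voevodsky's triangulated category $\DM_c(k)$ the morphisms are higher Chow groups, but no motivic t-structure is known. Nori's category $\mcal(k)$ is abelian and Tannakian, but its extension groups are not known to be given by algebraic cycles. Both have relative versions, and Tubach \cite{Tub} has connected them by a realisation functor
\[\Nor^*\colon\DM_c(X)\to\dcal^b(\Mp(X))\]
compatible with the six operations. The main conjecture of the subject is that $\Nor^*$ is an equivalence. Tubach proves that this is the case if the motivic t-structure exists over all fields of characteristic zero.

The existence of that t-structure contains statements of two kinds. Some say that there are few cycles, like the Beilinson--Soul\'e vanishing conjecture or the injectivity of regulators. Others say that there are many: by Beilinson \cite{Bei12}, the t-structure implies Grothendieck's standard conjectures. For Tate motives, Levine \cite{Lev93} showed that a statement of the first kind is enough. For general motives, Hanamura's construction \cite{Han99} assumes the standard conjectures together with Murre's conjectures and a generalised Beilinson--Soul\'e vanishing. Ayoub's approach \cite[Section 3]{Ayo17} rests on two conjectures, the conservativity of the Betti realisation and the vanishing of the higher homology of his motivic Hopf algebra.

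We prove that one injectivity statement implies all of these. For a smooth $k$-variety $X$, the functor $\Nor^*$ gives maps
\begin{equation}\label{reg}
\HH^p_{\mathrm{M}}(X,\Q(q))\to\Hom_{\dcal^b(\mcal(k))}(\Nor^*M(X),\Q(q)[p])
\end{equation}
on motivic cohomology, which we call the \emph{Nori regulators} of $X$. The classical regulators factor through them.

\begin{thm}[Theorem \ref{main}]\label{mainintro}
The following assertions are equivalent.
\begin{enumerate}
\item The functor $\Nor^*\colon\DM_c(X)\to\dcal^b(\Mp(X))$ is an equivalence for every scheme $X$ of finite type over a field of characteristic zero.
\item The motivic t-structure exists on $\DM_c(\Q)$.
\item The functor $\Nor^*\colon\DM_c(\Q)\to\dcal^b(\mcal(\Q))$ is faithful.
\item The Nori regulators of all smooth $\Q$-varieties are injective.
\item The Nori regulators of all smooth projective varieties over the fields $\Q(t_1,\dots,t_n)$ are injective.
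\item The Betti realisation is faithful on the objects of $\DM_c(\C)$ whose realisation is concentrated in degree $0$.
\end{enumerate}
They remain equivalent if ``faithful'' is replaced by ``full'' in 3, or ``injective'' by ``surjective'' in 4 or 5.
\end{thm}

Classical regulators are expected to be injective over fields of arithmetic nature; see \cite{Bei86,Jan90}, and \cite[Section 2]{Jan94} for Chow groups over finitely generated fields. Each of the usual forms of this expectation therefore implies the whole conjectural picture.

\begin{cor}[Corollary \ref{classical}]
Assume one of the following, for all $p$ and $q$.
\begin{enumerate}
\item[(a)] For some prime $\ell$, the map $\HH^p_{\mathrm M}(X,\Q(q))\to\HH^p_{\mathrm{cont}}(X,\Q_\ell(q))$ is injective for all smooth projective varieties $X$ over the fields $\Q(t_1,\dots,t_n)$.
\item[(b)] For some prime $\ell$, the same map is injective for all smooth $\Q$-varieties $X$.
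\item[(c)] Beilinson's regulator to absolute Hodge cohomology is injective on $\HH^p_{\mathrm M}(X,\Q(q))$ for all smooth $\Q$-varieties $X$.
\end{enumerate}
Then over every field of characteristic zero the motivic t-structure exists and $\DM_c(k)\simeq\dcal^b(\mcal(k))$. In particular the standard conjectures, the Beilinson--Soul\'e conjecture, the conservativity conjecture and the Kimura--O'Sullivan conjecture hold in characteristic zero.
\end{cor}

We do not prove that the equivalent assertions of Theorem \ref{mainintro} are true. The theorem reduces the existence of mixed motives, including its part about the existence of algebraic cycles, to injectivity. Its proof has two ingredients.

The first explains how an injectivity statement can produce new objects. It is an analogue of Levine's theorem in which no weight filtration is given in advance.

\begin{thm}[Theorem \ref{criterion}]
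Let $\ccal$ be a rigid, idempotent complete, $\Q$-linear stable $\infty$-category with an exact symmetric monoidal functor $\omega\colon\ccal\to\dcal^b(\Q)$. Let $\fcal$ be the category of objects which $\omega$ sends to degree $0$. If $\Hom(\one,F[i])\to\HH^i(\omega F)$ is injective for all $F\in\fcal$ and $i\leqslant0$, then $\fcal$ is Tannakian and is the heart of a bounded t-structure on the thick subcategory that it generates.
\end{thm}

The point is to construct the kernel of a morphism $f$ of $\fcal$. By faithfulness, $f$ satisfies all the equivariant identities satisfied by the matrix $\omega(f)$. So we can evaluate at $f$ any equivariant perfect complex on a determinantal variety. On the open stratum of that variety the universal matrix has a kernel, and Thomason's localisation theorem carries this kernel to $\ccal$. The idea of describing a tensor category by equivariant sheaves modulo torsion is due to O'Sullivan \cite{OSu}, who uses it to embed a category into an abelian one; see also \cite{CEOP}. Here the missing objects are shown to lie in $\ccal$ already.

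The second ingredient is geometric. Injectivity is not stable under extensions, so no d\'evissage leads from varieties to arbitrary motives. We use direct factors instead.

\begin{thm}[Proposition \ref{smooth} and Theorem \ref{embedding}]
Let $k$ be a field of characteristic zero and $N\in\DM_c(k)$.
\begin{enumerate}
\item Up to twist and shift, $N$ is a direct factor of the motive of a smooth $k$-variety.
\item There are a rational function field $K=k(t_1,\dots,t_m)$ and a smooth projective $K$-variety $Y$ such that, up to twist and shift, $N$ is a direct factor of $\pi_*M(Y)$, where $\pi\colon\Spec K\to\Spec k$.
\end{enumerate}
\end{thm}

Thus the higher Chow groups of open or singular varieties embed in those of smooth projective varieties, at the cost of adding variables to the base field.

\section*{Organisation of the paper.}

Section \ref{recoll} states the results of Tubach and Ayoub that we use and recalls the specialisation maps. In Section \ref{kernels} we prove the criterion for the existence of a t-structure. Section \ref{factors}, which is independent of Section \ref{kernels}, realises motives as direct factors of motives of varieties. In Section \ref{comparison} we combine the two and deduce the statements about regulators.

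\subsection*{Notations and conventions}

All fields have characteristic zero and all motives have rational coefficients. A variety is a reduced quasi-projective scheme over a field. We use cohomological indexing for t-structures. In an $\infty$-category, $\Hom$ denotes $\pi_0$ of the mapping space, and the words ``faithful'' and ``full'' refer to homotopy categories.

\section{Recollections.}\label{recoll}

\subsection{Voevodsky motives and Nori motives.}

We write $\DM(X)$ for the $\infty$-category of rational \'etale motives and $\DM_c(X)$ for its compact objects. We freely use the six operations, localisation, purity and continuity \cite{CD19}. Over a field all compact objects are dualisable. For $p\colon X\to\Spec k$ separated of finite type we set
\[M(X)=p_!p^!\Q,\qquad M^c(X)=p_*p^!\Q,\qquad h(X)=p_*\Q=M(X)^\vee,\]
and $\HH^p_{\mathrm M}(X,\Q(q))=\Hom(M(X),\Q(q)[p])$. If $D\subset X$ is closed and $j$ is the inclusion of its complement, we set $h(X,D)=p_*j_!\Q$.

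For $k\subset\C$, let $B^*\colon\DM(k)\to\dcal(\Q)$ be the Betti realisation and $B_*$ its right adjoint. Let $\fcal(k)\subset\DM_c(k)$ be the full subcategory of objects whose Betti realisation is concentrated in degree $0$. A \emph{motivic t-structure} is a non-degenerate t-structure on $\DM_c(k)$ for which the tensor product and the realisations are t-exact. If it exists, it is bounded, its heart is $\fcal(k)$, and $B^*$ is faithful on the heart \cite[1.3]{Bei12}.

We write $\Mp(X)$ for the category of perverse Nori motives of Ivorra and Morel \cite{IM}, and $\mcal(k)=\Mp(\Spec k)$. For $k\subset\C$, the functor $\HH^0B^*$ factors as a homological functor $\HH_{\mathrm{univ}}\colon\DM_c(k)\to\mcal(k)$ followed by a faithful exact functor to vector spaces, and this factorisation is universal. An exact functor out of $\mcal(k)$ is determined up to isomorphism by its composition with $\HH_{\mathrm{univ}}$.

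\begin{thm}[{Tubach, \cite[Sections 4.1 and 4.2]{Tub}}]\label{tubach}
For $X$ of finite type over a field there is an exact symmetric monoidal functor $\Nor^*\colon\DM_c(X)\to\dcal^b(\Mp(X))$ with the following properties.
\begin{enumerate}
\item The $\ell$-adic realisations, and the Betti and Hodge realisations when they are defined, factor through $\Nor^*$.
\item There is a commutative algebra $\nscr\in\DM(\Q)$ such that, for every $X$, the category $\Ind\dcal^b(\Mp(X))$ is the category of modules over the pullback of $\nscr$ to $X$, and $\Nor^*$ is the free module functor.
\item Over a field, $\HH^0\circ\Nor^*\simeq\HH_{\mathrm{univ}}$.
\end{enumerate}
\end{thm}

\begin{thm}[{Ayoub, \cite[Corollaire 2.105]{Ayo14}}]\label{ayoub}
For $k\subset\C$ we have $\HH^i(B^*B_*\Q)=0$ for all $i>0$.
\end{thm}

\subsection{Symbols and specialisation.}

A unit $t$ has a class $\{t\}\colon\Q\to\Q(1)[1]$, and we write $\{t_1,\dots,t_n\}$ for a product of such classes. Let $S=\Spec k[t]_{(t)}$. For an $S$-scheme $\ycal$ we denote by $\ycal_0$ and $\ycal_\eta$ its special and generic fibres.

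\begin{lem}\label{spec}
Let $K/k$ be a field extension and $\pi\colon\Spec K\to\Spec k$.
\begin{enumerate}
\item If $K=k(t_1,\dots,t_n)$ and $N\in\DM(k)$, the map $N\to\pi_*\pi^*N(n)[n]$ given by $\{t_1,\dots,t_n\}$ has a retraction.
\item Let $K=k(t)$. Let $Z$ be proper over $k$, let $\ycal$ be proper over $S$, and let $Z\times S\to\ycal$ be an $S$-morphism. Then $M(Z)\to M(\ycal_0)$ factors through the map $M(Z)\to\pi_*M(\ycal_\eta)$ adjoint to $M(Z_K)\to M(\ycal_\eta)$.
\item The functor $\pi^*\colon\DM_c(k)\to\DM_c(K)$ is faithful.
\end{enumerate}
\end{lem}

\begin{proof}
Suppose first that $K=k(t)$, and let $i$ and $j$ be the inclusions of the closed and generic points of $S$. For $A\in\DM(S)$, multiplication by $\{t\}$ followed by the boundary map of the localisation triangle gives a map
\[\mathrm{sp}_A\colon\pi_*j^*A\to\pi_*j^*A(1)[1]\to i^!A(1)[2],\]
natural in $A$. If $A$ is the pullback of $N\in\DM(k)$, purity identifies the target with $N$. As $\{t\}$ has residue $1$, the map $\mathrm{sp}_A$ is then a retraction of $N\to\pi_*\pi^*N$. This proves 1 for $n=1$, and the general case follows by adding the variables one at a time.

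For 2, let $g\colon\ycal\to S$ be the structure map and $A=g_*g^!\Q$. Then $j^*A=M(\ycal_\eta)$. By base change and $i^!\Q=\Q(-1)[-2]$ we have $i^!A(1)[2]=M(\ycal_0)$; no flatness is needed here. We conclude by the naturality of $\mathrm{sp}$ for the map $M(Z)_S\to A$.

For 3, write $K$ as a filtered union of smooth $k$-algebras. By continuity, a morphism killed by $\pi^*$ vanishes over a nonempty smooth $k$-scheme, hence over a finite extension $k'$ of $k$. It then vanishes over $k$, because $\Q$ is a direct factor of $h(\Spec k')$.
\end{proof}

\section{Constructing kernels in tensor categories.}\label{kernels}

\subsection*{Hypothesis on the fibre functor.}

In this section $\ccal$ is a small, idempotent complete, $\Q$-linear, stably symmetric monoidal $\infty$-category in which every object is dualisable, and $\omega\colon\ccal\to\dcal^b(\Q)$ is an exact symmetric monoidal functor. Let $\fcal\subset\ccal$ be the full subcategory of objects $F$ such that $\omega F$ is concentrated in degree $0$. It is stable under extensions, direct factors, tensor products and duals.

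\begin{defi}
The pair $(\ccal,\omega)$ satisfies \emph{condition} (H) if for every $F\in\fcal$ and $i\leqslant0$ the map $\Hom_\ccal(\one,F[i])\to\HH^i(\omega F)$ is injective.
\end{defi}

\begin{lem}\label{first}
Under \textup{(H)}, the category $\fcal$ is an ordinary additive category, $\omega$ is faithful on $\fcal$, and $\omega$ is conservative on $\ccal$.
\end{lem}

\begin{proof}
Applying (H) to $F^\vee\otimes F'$, we see that $\Hom_\ccal(F,F'[i])=0$ for $i<0$ and that $\omega$ is injective on $\Hom_\ccal(F,F')$. An object $N$ with $\omega N=0$ belongs to $\fcal$, so its identity is zero.
\end{proof}

\subsection{Equivariant complexes on determinantal varieties.}

We assume (H) and fix a morphism $f\colon F\to F'$ in $\fcal$. Set $V=\omega F$, $V'=\omega F'$ and $G=\mathrm{GL}(V)\times\mathrm{GL}(V')$. The map $\omega(f)$ is a rational point $x$ of the affine space $H=V^\vee\otimes V'$. Let $r$ be its rank, let $D\subset H$ be the closed subvariety of maps of rank $\leqslant r$, and let $O\subset D$ be the open subset of maps of rank exactly $r$.

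A \emph{word} $w$ is a finite sequence of the four symbols $V,V^\vee,V',V'^\vee$. It defines by tensor product a representation $V_w$ of $G$. Substituting $F$ and $F'$, it also defines an object $F_w\in\fcal$ with $\omega F_w=V_w$. Let $\pcal$ be the category of $G$-equivariant vector bundles on $D$ which are finite direct sums of bundles $V_w\otimes\oscr_D$.

\begin{lem}\label{evaluate}
There is an additive functor $\Phi\colon\pcal\to\fcal$ such that $\omega\Phi$ is the fibre at $x$, and which sends the tautological map $V\otimes\oscr_D\to V'\otimes\oscr_D$ to $f$.
\end{lem}

\begin{proof}
We set $\Phi(V_w\otimes\oscr_D)=F_w$. A morphism $V_w\otimes\oscr_D\to V_{w'}\otimes\oscr_D$ is an equivariant morphism of schemes $\phi\colon D\to\Hom(V_w,V_{w'})$. As $\omega$ is faithful on $\fcal$, it suffices to show that $\phi(x)$ is the image of a morphism $F_w\to F_{w'}$. That morphism is then unique, and functoriality is automatic.

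Since $G$ is linearly reductive, $\phi$ extends to an equivariant polynomial map on $H$. Hence there are finitely many equivariant linear maps $\phi_d\colon H^{\otimes d}\otimes V_w\to V_{w'}$ with
\[\phi(x)=\sum_d\phi_d(x^{\otimes d}\otimes-).\]
By the first fundamental theorem of invariant theory, each $\phi_d$ is a linear combination of maps built from symmetries, evaluations and coevaluations. These exist in $\fcal$, and $x$ is the image of the map $\one\to F^\vee\otimes F'$ defined by $f$. So $\phi(x)$ is in the image of $\omega$.
\end{proof}

For $T=D$ or $O$, we write $\dcal^G(T)$ for the $\infty$-category of quasi-coherent complexes on the stack $[T/G]$, and $\dcal^G_c(T)$ for its compact objects.

\begin{prop}\label{orbit}
Equivariant vector bundles on $O$ belong to $\dcal^G_c(O)$. The functor $\Phi$ factors through an exact functor $\overline\Phi\colon\dcal^G_c(O)\to\ccal$ such that $\omega\overline\Phi\simeq x^*$.
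\end{prop}

\begin{proof}
The scheme $D$ is affine, $G$ is linearly reductive, and every irreducible representation of $G$ is a direct factor of some $V_w$. So the objects of $\pcal$ are compact projective generators of $\dcal^G(D)$, and $\dcal^G_c(D)$ is the idempotent completion of the category $\kcal^b(\pcal)$ of bounded complexes. An additive functor from $\pcal$ to a stable $\infty$-category extends uniquely to an exact functor on $\kcal^b(\pcal)$ \cite[Section 7.4]{BCKW}. As $\ccal$ is idempotent complete, we get an exact functor $\Phi\colon\dcal^G_c(D)\to\ccal$, and $\omega\Phi\simeq x^*$ by uniqueness.

The restriction $\dcal^G(D)\to\dcal^G(O)$ has a fully faithful right adjoint, and its kernel consists of the complexes supported on $D\setminus O$. This closed subset is cut out by the $r\times r$ minors, which span a representation of $G$. Their Koszul complex $\mathrm{Kos}$ is therefore equivariant. If $N$ is supported on $D\setminus O$ and $\mathrm{Kos}\otimes N=0$, then $N=0$. It follows that the kernel is generated by the compact objects $\mathrm{Kos}^\vee\otimes V_w$.

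By the localisation theorem of Thomason and Neeman \cite[Theorem 2.1]{Nee92}, restriction preserves compact objects, and $\dcal^G_c(O)$ is the idempotent completion of the Verdier quotient of $\dcal^G_c(D)$ by the complexes which vanish on $O$. In particular the unit of $\dcal^G(O)$ is compact, hence so is every dualisable object. If $N\in\dcal^G_c(D)$ vanishes on $O$, then $\omega\Phi(N)=x^*N=0$, so $\Phi(N)=0$ by Lemma \ref{first}. Thus $\Phi$ factors through $\dcal_c^G(O)$, and so does the equivalence $\omega\Phi\simeq x^*$.
\end{proof}

\subsection{The t-structure.}

\begin{thm}\label{criterion}
If $(\ccal,\omega)$ satisfies \textup{(H)}, then $\fcal$ is the heart of a bounded t-structure on the thick subcategory of $\ccal$ that it generates. The tensor product and $\omega$ are t-exact, and $\fcal$ is Tannakian with fibre functor $\omega$.
\end{thm}

\begin{proof}
Let $f$ be a morphism of $\fcal$, and keep the notation above. On $O$ the tautological map has constant rank, so its kernel $\mathscr K$ and its cokernel $\mathscr Q$ are equivariant vector bundles. By Proposition \ref{orbit}, the objects $\overline\Phi(\mathscr K)$ and $\overline\Phi(\mathscr Q)$ lie in $\fcal$, and there is an exact triangle
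\[\overline\Phi(\mathscr K)[1]\to\mathrm{cone}(f)\to\overline\Phi(\mathscr Q).\]
In the language of \cite[Section 1.2]{BBD}, every morphism of $\fcal$ is admissible. There are no negative extensions between objects of $\fcal$, so $\fcal$ is an admissible abelian subcategory by \cite[Proposition 1.2.4]{BBD}. It is stable under extensions, hence by \cite[Proposition 1.3.13]{BBD} it is the heart of a bounded t-structure on the triangulated subcategory that it generates. A triangulated category with a bounded t-structure is idempotent complete \cite{LC07}, so this subcategory is thick.

The tensor product and $\omega$ preserve the hearts of bounded t-structures, hence are t-exact. Finally $\fcal$ is rigid and abelian, and $\omega$ is a faithful exact tensor functor on it.
\end{proof}

\begin{cor}\label{tstructure}
Let $k\subset\C$. If $(\DM_c(k),B^*)$ satisfies \textup{(H)}, then the motivic t-structure exists on $\DM_c(k)$.
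\end{cor}

\begin{proof}
We have to see that $\fcal(k)$ generates $\DM_c(k)$ as a thick subcategory. As $\fcal(k)$ is stable under twists, it is enough to reach $h(X)$ for all affine varieties $X$. We use induction on $n=\dim X$. By Nori's basic lemma \cite[Section 2.5]{HMS17}, there is a closed $Y\subset X$ of dimension $<n$ such that $\HH^i(X(\C),Y(\C);\Q)=0$ for $i\neq n$. Then $h(X,Y)[n]\in\fcal(k)$, and we conclude with the triangle $h(X,Y)\to h(X)\to h(Y)$.
\end{proof}

\section{Motives as direct factors of varieties.}\label{factors}

In this section $k$ is any field of characteristic zero, and no conjecture is assumed. For $N,N'\in\DM(k)$ we write $N\prec N'$ if $N$ is a direct factor of $N'(a)[b]$ for some integers $a$ and $b$. This relation is transitive, and it is preserved by duality on $\DM_c(k)$.

\subsection{Affine varieties.}

\begin{lem}\label{poset}
For every $N\in\DM_c(k)$ there is a diagram $(X_j)_{j\in J}$ of smooth affine varieties, indexed by a finite poset, such that $N\prec\colim_JM(X_j)$.
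\end{lem}

\begin{proof}
If a compact object is a direct factor of a filtered colimit, it is a direct factor of one of the terms. We use this three times.

Every object of $\DM(k)$ is a sequential colimit of twists and shifts of objects coming from the effective category, and the latter is a localisation of the category of presheaves of spectra on smooth affine varieties. Next, a presheaf of spectra is a sequential colimit of shifts of suspension spectra $\Sigma^\infty P$, and $\Sigma^\infty P$ is a direct factor of $\Sigma^\infty_+P$. So $N\prec M(P)$, where $M(P)$ is the motive of a presheaf of spaces $P$ on smooth affine varieties.

Finally, $P$ is a colimit of representable presheaves. Every simplicial set receives a cofinal map from the nerve of a poset \cite[Variant 4.2.3.15]{Lur09}, so we may take this colimit to be indexed by a poset. It is then the filtered colimit of the colimits over the finite subposets.
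\end{proof}

\begin{prop}\label{affine}
For every $N\in\DM_c(k)$ there is an affine variety $Y$, possibly singular, such that $N\prec M(Y)$.
\end{prop}

\begin{proof}
Take a diagram as in Lemma \ref{poset}, with transition maps $f_{ji}\colon X_j\to X_i$ for $j\leqslant i$. We first turn these maps into closed immersions. Embed each $X_j$ as a closed subvariety of an affine space $V_j$, let $V=\prod_jV_j$, and set
\[X'_j=\{(v_i)_i\in V\mid v_j\in X_j\text{ and }v_i=f_{ji}(v_j)\text{ for all }i\geqslant j\}.\]
Then $X'_j\subset X'_i$ for $j\leqslant i$. The projections $X'_j\to X_j$ form a map of diagrams, and they are trivial bundles in affine spaces. So we may assume that the $X_j$ are closed subvarieties of $V$ and that the transition maps are inclusions.

We now build the homotopy colimit geometrically. For a nonempty chain $\sigma\subset J$, let $\Delta^\sigma\subset\A^J$ be defined by $\sum t_j=1$ and $t_j=0$ for $j\notin\sigma$. Let $Q$ be the finite poset of pairs $(j,\sigma)$ with $j\leqslant\min\sigma$, ordered componentwise. Set
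\[Y_{(j,\sigma)}=X_j\times\Delta^\sigma,\qquad Y=\bigcup_{q\in Q}Y_q\subset V\times\A^J.\]
We claim that both maps
\[\colim_JM(X_j)\leftarrow\colim_QM(Y_q)\to M(Y)\]
are equivalences.

For the left map, by homotopy invariance it suffices to show that $Q\to J$ is cofinal. For $j_0\in J$, the poset of pairs $(j,\sigma)$ with $j\geqslant j_0$ is contractible, because of the natural inequalities
\[(j,\sigma)\geqslant(j_0,\sigma)\leqslant(j_0,\sigma\cup\{j_0\})\geqslant(j_0,\{j_0\}).\]

For the right map, by duality it suffices to show that $\Q_Y\to\lim_{Q^{\mathrm{op}}}(i_q)_*\Q_{Y_q}$ is an equivalence in $\DM_c(Y)$, where $i_q$ is the inclusion of $Y_q$. This can be checked after pullback to the points $y=(v,t)$ of $Y$. There the limit computes the rational cohomology of the upward closed subposet $Q_y=\{q\mid y\in Y_q\}$. Let $\tau$ be the support of $t$. It is a nonempty chain, and $v\in X_{\min\tau}$. The natural inequalities
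\[(j,\sigma)\geqslant(j,\tau)\leqslant(\min\tau,\tau)\]
in $Q_y$ show that $Q_y$ is contractible.
\end{proof}

\subsection{Smooth varieties and projective varieties.}

The next lemma uses the hypersurfaces $uv=s$, in the same way as the smooth models of motivic spheres of Asok, Doran and Fasel \cite{ADF17}.

\begin{lem}\label{uv}
Let $X$ be a smooth connected variety, and let $D=D_1\cup\dots\cup D_r$ be a union of smooth divisors meeting transversally. There is a smooth connected variety $U$ such that $h(X,D)\prec h(U)$.
\end{lem}

\begin{proof}
We use induction on $r$, the case $r=0$ being trivial. Set $D'=D_2\cup\dots\cup D_r$. Let $\rho\colon W\to X$ be the deformation to the normal cone of $D_1$, that is, the blow-up of $X\times\A^1$ along $D_1\times0$ minus the strict transform of $X\times0$. If $s$ is a local equation of $D_1$ and $v$ is the coordinate of $\A^1$, then $W$ is locally the hypersurface $uv=s$ in $X\times\A^2$.

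Thus $W$ is smooth and connected, $W_0=\{v=0\}$ is a line bundle over $D_1$, and $W\setminus W_0=X\times\Gm$. The divisors $W_0,\rho^{-1}D_2,\dots,\rho^{-1}D_r$ are smooth and meet transversally. By induction it suffices to prove that $h(X,D)\prec h(W,\rho^{-1}D')$.

Let $i$ and $j$ be the inclusions of $W_0$ and of its complement, and let $E\in\DM_c(W)$ be the extension by zero of $\Q$ from $W\setminus\rho^{-1}D'$. By transversality and purity, the Gysin triangle $\Q\to j_*\Q\to i_*\Q(-1)[-1]$ commutes with restriction to the intersections of the $\rho^{-1}D_l$, $l\geqslant2$. Hence $E\otimes j_*\Q\simeq j_*j^*E$. Tensoring the Gysin triangle with $E$ and pushing forward to $\Spec k$, we obtain an exact triangle
\[h(W,\rho^{-1}D')\to h(X,D')\oplus h(X,D')(-1)[-1]\xrightarrow{\partial}h(D_1,D_1\cap D')(-1)[-1],\]
where the two middle summands correspond to the classes $1$ and $\{v\}$ on $\Gm$. The first class extends to $W$ and the second has residue $1$. So $\partial$ vanishes on the first summand and is, up to sign, the restriction map on the second. The fibre of that restriction is $h(X,D)(-1)[-1]$. Therefore
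\[h(W,\rho^{-1}D')\simeq h(X,D')\oplus h(X,D)(-1)[-1].\qedhere\]
\end{proof}

\begin{prop}\label{smooth}
For every $N\in\DM_c(k)$ there are a smooth connected variety $U$ and a projective variety $Z$ such that $N\prec M(U)$ and $N\prec M(Z)$.
\end{prop}

\begin{proof}
Take $Y$ as in Proposition \ref{affine}, and embed $Y_+=Y\sqcup\Spec k$ as a closed subvariety of positive codimension in some $\A^n$. Then $h(Y)\simeq h(\A^n,Y_+)[1]$. Let $X\to\A^n$ be a projective log resolution which is an isomorphism outside $Y_+$, and let $D$ be the reduced preimage of $Y_+$. By properness $h(X,D)\simeq h(\A^n,Y_+)$. Lemma \ref{uv} and duality give $N\prec M(U)$.

Applying this to $N^\vee$ and using Poincar\'e duality, we find a smooth variety $U'$ with $N\prec M^c(U')$. Choose a projective compactification $\overline U$ of $U'$, and let $Z$ be obtained by gluing two copies of $\overline U$ along $\overline U\setminus U'$. The fold map $Z\to\overline U$ is finite, so $Z$ is projective. The fold map also splits the localisation triangle $M(\overline U)\to M(Z)\to M^c(U')$. Hence $N\prec M(Z)$.
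\end{proof}

\subsection{Smooth projective varieties over function fields.}

We will embed $Z$ in a smooth projective variety which degenerates to a scheme containing $Z\times B^\circ$ as an open subset. Here $B^\circ$ is an auxiliary variety of large dimension, with a point $b$ whose class is detected by a symbol. The embedded copy of $Z$ will specialise to $Z\times b$.

\begin{constr}\label{cubics}
Let $e\geqslant1$ and $L=k(u_1,v_1,\dots,u_e,v_e)$. Let $E_l\subset\PP^2_L$ be the cubic
\[xyz=q_l\,(x+y+z)^3,\qquad q_l=\frac{u_lv_l}{(u_l+v_l+1)^3}.\]
It is smooth because $q_l\neq0,1/27$. It contains $b_l=(u_l:v_l:1)$, and it meets the line $x=0$ only at $o=(0:-1:1)$. Set
\[B=\prod_lE_l,\qquad b=(b_l)_l,\qquad\lcal=\boxtimes_l\,\oscr(1).\]
Let $s\in\HH^0(B,\lcal)$ be the product of the coordinates $x$. Its non-vanishing locus is $B^\circ=\prod_l(E_l\setminus o)$, which contains $b$.
\end{constr}

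\begin{lem}\label{symbol}
There is a map $\mu\colon M^c(B^\circ)\to\Q(2e)[2e]$ in $\DM_c(L)$ whose composition with $b\colon\Q\to M^c(B^\circ)$ is $\pm\{u_1,v_1,\dots,u_e,v_e\}$.
\end{lem}

\begin{proof}
Taking tensor products, it is enough to treat one factor $E_l$. We use the classical element $\{x/z,y/z\}$ of $K_2$ of its function field. The two functions have zeros and poles only at $(0:-1:1)$, $(-1:0:1)$ and $(1:-1:0)$, and the tame symbols at these points are $\pm1$. So the symbol extends to a class $\mu_l\in\HH^2_{\mathrm M}(E_l,\Q(2))$.

The value of $\mu_l$ at a rational point is, up to sign, the residue of $\{\varpi\}\cdot\mu_l$, where $\varpi$ is a uniformiser. At $b_l$ this gives $\{u_l,v_l\}$. At $o$ it gives $0$, because rationally $\{x/z,y/z\}=\{x/z,-y/z\}$ and $-y/z$ is a unit with value $1$ at $o$. Hence $\mu_l\colon M(E_l)\to\Q(2)[2]$ factors through the cone of $M(o)\to M(E_l)$, which is $M^c(E_l\setminus o)$.
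\end{proof}

\begin{lem}\label{bertini}
Let $Z\subset\PP^n_k$ be the zero scheme of forms $f=(f_1,\dots,f_r)$ of the same degree $d$, and take $e=n+r$. There are sections $g=(g_1,\dots,g_r)$ of $\oscr(d)\boxtimes\lcal$ on $\PP^n_L\times B$ which vanish on $\PP^n_L\times b$ and such that $fs+g$ is transverse to the zero section.
\end{lem}

\begin{proof}
Let $\Gamma$ be the $L$-vector space of all $g$ vanishing on $\PP^n_L\times b$. As $\lcal$ is very ample, $\Gamma$ generates $(\oscr(d)\boxtimes\lcal)^r$ outside $\PP^n_L\times b$. By Bertini's theorem in characteristic zero, $fs+g$ is transverse there for general $g$.

At a zero $(z,b)$ of $fs+g$ we have $f(z)=0$. So the derivative of $fs+g$ in the direction of $B$ is that of $g$. This derivative is the value at $z$ of an $r\times e$ matrix of forms of degree $d$, and every such matrix occurs because $\lcal$ is very ample. Matrices of rank $<r$ have codimension $e-r+1=n+1$. So for general $g$ the matrix has rank $r$ at every point of $\PP^n$. Since $L$ is infinite, we can choose $g$ rational over $L$.
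\end{proof}

\begin{thm}\label{embedding}
For every $N\in\DM_c(k)$ there are a field $K=k(t_1,\dots,t_m)$ and a smooth projective equidimensional $K$-variety $Y$ such that $N\prec\pi_*M(Y)$, where $\pi\colon\Spec K\to\Spec k$.
\end{thm}

\begin{proof}
By Proposition \ref{smooth} we may assume that $N=M(Z)$ with $Z$ as in Lemma \ref{bertini}. With the notation of that lemma, set
\[\ycal=\{fs+tg=0\}\subset\PP^n_L\times B\times\A^1_L.\]
This scheme is proper over $\A^1_L$ and contains $Z_L\times b\times\A^1_L$. The set of parameters $t$ for which $fs+tg$ is transverse to the zero section is open and contains $1$. So the generic fibre $Y$ is smooth, projective and equidimensional over $K=L(t)$. The open subset $s\neq0$ of the special fibre $\ycal_0$ is $Z_L\times B^\circ$.

Let $\pi'\colon\Spec K\to\Spec L$. Consider the composition
\[M(Z_L)\to\pi'_*M(Y)\to M(\ycal_0)\to M(Z_L)\otimes M^c(B^\circ)\xrightarrow{1\otimes\mu}M(Z_L)(2e)[2e],\]
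in which the second map is given by Lemma \ref{spec}(2) and the third is the restriction to the open subset. The composition of the first three maps is $1\otimes b$. By Lemma \ref{symbol}, the whole composition is multiplication by $\pm\{u_1,v_1,\dots,u_e,v_e\}$. Its adjoint over $k$ has a retraction by Lemma \ref{spec}(1), and it factors through $M(Z)\to\pi_*M(Y)$. Hence the latter map has a retraction.
\end{proof}

\section{The comparison theorem and applications.}\label{comparison}

\subsection{From the t-structure to Nori motives.}

Tubach's comparison theorem assumes the motivic t-structure over all fields, whereas we will only have it over $\Q$. We bridge the gap with Theorem \ref{ayoub}. The argument is close to the discussions in \cite[Section 3]{Ayo17} and \cite{Pri}.

\begin{prop}\label{onefield}
Let $k\subset\C$. If the motivic t-structure exists on $\DM_c(k)$, then $B^*B_*\Q$ is concentrated in degree $0$ and $\Nor^*\colon\DM_c(k)\to\dcal^b(\mcal(k))$ is an equivalence.
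\end{prop}

\begin{proof}
Write $\fcal=\fcal(k)$. The Betti realisation is faithful and exact on $\mcal(k)$, so $\Nor^*$ is t-exact. The universal property of $\mcal(k)$ gives an exact functor $T\colon\mcal(k)\to\fcal$ with $T\HH_{\mathrm{univ}}\simeq\HH^0$. By Theorem \ref{tubach}(3), $T\,\Nor^*$ is the identity of $\fcal$. Also
\[\Nor^*\,T\,\HH_{\mathrm{univ}}\simeq\Nor^*\HH^0\simeq\HH^0\Nor^*\simeq\HH_{\mathrm{univ}},\]
so $\Nor^*T$ is the identity of $\mcal(k)$. Thus $\Nor^*$ is an equivalence on the hearts.

The t-structure extends to $\DM(k)=\Ind\DM_c(k)$, with heart $\Ind\fcal$, and $B^*$ is t-exact for it. Objects of $\fcal$ have finite length, so each object of $\Ind\fcal$ is the filtered union of its subobjects lying in $\fcal$. Hence $B^*$ is faithful on $\Ind\fcal$. The object $A=B_*\Q$ lies in $\DM(k)^{\geqslant0}$ by adjunction, and $\HH^iA=0$ for $i>0$ by Theorem \ref{ayoub}. So $\tau^{\geqslant1}A$ lies in $\DM(k)^{\geqslant n}$ for all $n$. As compact objects are bounded, it is zero. Therefore $A\in\Ind\fcal$, which proves the first assertion.

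Let $c\colon F\to F'[n]$ with $F,F'\in\fcal$ and $n>0$. The object $B_*B^*F'$ is a finite sum of copies of $A$, so it lies in $\Ind\fcal$. The unit $F'\to B_*B^*F'$ is a monomorphism, since it splits after applying $B^*$. It kills $c$, because
\[\Hom(F,B_*B^*F'[n])=\Hom(B^*F,B^*F'[n])=0.\]
As $F$ is compact, $c$ is already killed by a monomorphism $F'\to F''$ in $\fcal$. By \cite[Proposition 3.1.16]{BBD}, the functor $\dcal^b(\fcal)\to\DM_c(k)$ is an equivalence. An exact functor on $\dcal^b(\fcal)$ is determined by its restriction to $\fcal$ \cite[Corollary 7.4.12]{BCKW}. So the composition $\dcal^b(\fcal)\to\DM_c(k)\to\dcal^b(\mcal(k))$ is induced by the equivalence of the hearts, and $\Nor^*$ is an equivalence.
\end{proof}

\subsection{The comparison theorem.}

\begin{thm}\label{main}
Assertions 1 to 6 of Theorem \ref{mainintro} are equivalent to one another, to the variant of 3 with ``full'', and to the variants of 4 and 5 with ``surjective''.
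\end{thm}

\begin{proof}
Assertion 1 implies all the others and their variants. For the converse implications, consider for $N\in\DM_c(\Q)$ the map
\[r_N\colon\Hom_{\DM(\Q)}(\Q,N)\to\Hom_{\dcal^b(\mcal(\Q))}(\Q,\Nor^*N)=\Hom_{\DM(\Q)}(\Q,N\otimes\nscr),\]
where the equality is Theorem \ref{tubach}(2). The last expression defines $r_N$ for all $N\in\DM(\Q)$, naturally in $N$. By duality, $\Nor^*$ is faithful (\emph{resp.} full) if and only if $r_N$ is injective (\emph{resp.} surjective) for all compact $N$.

\emph{4 implies 3, in both variants.} By Proposition \ref{smooth} applied to $N^\vee$, the map $r_N$ is a retract of a Nori regulator of a smooth $\Q$-variety.

\emph{5 implies 3, in both variants.} By Theorem \ref{embedding}, $r_N$ is a retract of $r_{\pi_*P}$, where $P=M(Y)(a)[b]$ and $Y$ is smooth and projective over $K=\Q(t_1,\dots,t_m)$. The functor $\pi_*$ commutes with colimits and $\nscr$ is a filtered colimit of dualisable objects, so $\pi_*P\otimes\nscr\simeq\pi_*(P\otimes\pi^*\nscr)$. Hence $r_{\pi_*P}$ is the map
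\[\Hom_{\DM(K)}(\Q,P)\to\Hom_{\DM(K)}(\Q,P\otimes\pi^*\nscr).\]
By Theorem \ref{tubach}(2) over $K$ and Poincar\'e duality, this is a Nori regulator of $Y$.

\emph{If $\Nor^*$ is full, it is faithful.} Let $c\colon\Q\to N$ satisfy $\Nor^*c=0$, and let $a\colon N'\to\Q$ be its fibre. Then $\Nor^*a$ has a section, which by fullness is of the form $\Nor^*a'$. The endomorphism $aa'$ of the unit is a rational number, necessarily equal to $1$. So $c=caa'=0$.

\emph{3 implies 2.} For $F\in\fcal(\Q)$ the object $\Nor^*F$ lies in $\mcal(\Q)$. Hence $\Hom(\Q,\Nor^*F[i])$ vanishes for $i<0$ and injects into $B^*F$ for $i=0$. So faithfulness gives condition (H) for $(\DM_c(\Q),B^*)$, and Corollary \ref{tstructure} applies.

\emph{6 implies 2.} We again check (H) over $\Q$. Let $c\colon\Q\to F[-n]$ have zero Betti realisation, with $F\in\fcal(\Q)$ and $n\geqslant0$. Choose algebraically independent $t_1,\dots,t_n\in\C$. The product $c\cdot\{t_1,\dots,t_n\}$ is a morphism $\Q\to F_\C(n)$ of $\fcal(\C)$ with zero Betti realisation, so it vanishes. By Lemma \ref{spec}(3) it vanishes over $\Q(t_1,\dots,t_n)$, and then $c=0$ by Lemma \ref{spec}(1).

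\emph{2 implies 1.} By Proposition \ref{onefield}, $r_N$ is bijective for all compact $N$. Hence $\Q\to\nscr$ is an equivalence. By Theorem \ref{tubach}(2), the functor $\DM(X)\to\Ind\dcal^b(\Mp(X))$ is then an equivalence for every $X$, and we restrict it to compact objects.
\end{proof}

\subsection{Relations with the classical regulators.}

For a smooth variety $X$ over $k$, the $\ell$-adic realisation over $\Spec k$ induces the regulator with values in continuous \'etale cohomology $\HH^p_{\mathrm{cont}}(X,\Q_\ell(q))$. If $k\subset\C$, the Hodge realisation induces Beilinson's regulator with values in the absolute Hodge cohomology of $X_\C$ with coefficients in $\Q(q)$.

\begin{cor}\label{classical}
Assume one of the hypotheses \textup{(a)}, \textup{(b)}, \textup{(c)} of the introduction. Then $\Nor^*\colon\DM_c(X)\to\dcal^b(\Mp(X))$ is an equivalence for every $X$ of finite type over a field of characteristic zero. Over every such field $k$:
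\begin{enumerate}
\item The motivic t-structure exists and the classical realisations are conservative.
\item Grothendieck's standard conjectures hold.
\item For $X$ smooth, $\HH^p_{\mathrm M}(X,\Q(q))=0$ if $p<0$, or if $p=0$ and $q\neq0$.
\item All Chow motives are finite dimensional.
\item If $k\subset\C$, Ayoub's motivic Hopf algebra $B^*B_*\Q$ is concentrated in degree $0$.
\end{enumerate}
\end{cor}

\begin{proof}
By Theorem \ref{tubach}(1), the regulators in question factor through \eqref{reg}. So (a) implies assertion 5 of Theorem \ref{mainintro}, and (b) and (c) imply assertion 4. Theorem \ref{main} gives the equivalence, and 1 follows.

Point 2 follows from 1 by \cite[1.4 and 1.5]{Bei12}. For 3, the object $h(X)$ lies in degrees $\geqslant0$ and $\HH^0h(X)$ is an Artin motive. For 4, if $X$ is smooth and projective then $M(X)$ is a finite sum of shifts of objects of the heart \cite[1.4]{Bei12}. Each object of the heart is killed by an exterior power, so each summand is killed by an exterior or a symmetric power, according to the parity of the shift. Point 5 is part of Proposition \ref{onefield}.
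\end{proof}

\begin{rem}
Hypothesis (a) can be weakened. By continuity and Theorem \ref{tubach}(2), the Nori regulator of $X$ is the filtered colimit of the Nori regulators of its smooth models over $\Q$. So it is enough to assume injectivity into the colimit of the continuous \'etale cohomology groups, or of the absolute Hodge cohomology groups, of these models.
\end{rem}

\begin{rem}
For smooth projective varieties our argument needs function fields, and it needs the higher Chow groups. We do not know whether injectivity for smooth projective varieties over number fields alone, or for ordinary Chow groups alone, implies the existence of the motivic t-structure.
\end{rem}

\end{document}
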